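# Fourier coefficients of metaplectic cusp forms and vanishing cycles

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

**1.1.** This paper concerns the Ramanujan problem for cusp forms on the $n$-fold metaplectic cover of $SL_2$ over a function field with $q$ constants. Normalize the Fourier coefficients $\rho_f(m)$ of such a form so that their mean square is bounded (see 7.2). The problem is to prove that $\rho_f(m)\ll|m|^{\varepsilon}$ for squarefree $m$. The trivial exponent is $1/2$, and Weil's bound for Kloosterman sums leads to $1/4$.

Our main results are Theorems 6.4, 7.3 and 8.2. They

— show that the cohomology which computes a squarefree Fourier coefficient vanishes beyond a bounded distance above the middle degree;

— give, for every $n$, every function field of odd characteristic, every level and every squarefree $m$, the estimate
$$|\rho_f(m)|\le c_f\,(1+\deg m)\,|m|^{6/\log_2 q};$$

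— give the corresponding estimate of Linnik–Selberg type for sums of Kloosterman sums twisted by a power residue symbol.

Thus the Ramanujan bound with exponent $\varepsilon$ holds as soon as $q>2^{6/\varepsilon}$. This threshold does not depend on the curve, the level or the degree of the cover.

We do not obtain every $\varepsilon$ for one fixed $q$, and we improve on the exponent $1/4$ only for $q>2^{24}$. Automorphic forms enter only in Chapter 3, and all we use about a cusp form is the compactness of its support.

**1.2.** For $n=1$ the Ramanujan bound is Drinfeld's theorem [Dr]. For $n=2$, Iwaniec [Iw] passed the exponent $1/4$ over $\mathbb Q$, and Altuğ and Tsimerman [AT] obtained the full bound over the rational function field from a Waldspurger formula and the Riemann hypothesis. The bounds of [Dr] and [AT] are stronger than ours where they apply.

For $n\geq 3$ Whittaker models are not unique [KP]. Hecke operators do not determine the squarefree coefficients, and no formula in terms of $L$-values is known. We know of no earlier bound below $1/4$ for these cusp forms over function fields.

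**1.3.** The method resembles that of Finkelberg and Schechtman [FS]. They realize weight spaces of quantum groups as vanishing cycles of a conic sheaf along a linear form. They prove that this functor is exact by comparing it with its dual, and they split it into local pieces by an additivity theorem. We treat a Fourier coefficient as a functor of the same kind. Our comparison is Theorem 4.3, and our point-by-point analysis is Lemma 2.5. We use no theorem of [FS]. A link between that theory and twisted Whittaker models was found by Gaitsgory [G].

Færgeman and Raskin [FR] and Nadler and Taylor [NT] used Higgs fields to prove exactness of Whittaker functionals, in characteristic $0$, for untwisted sheaves with nilpotent singular support. Section 2 rests on the same geometry. Controlling cohomology by the dimension of a singular locus follows Katz [K3], and Section 5 adapts his argument in [K2]. Bounds for automorphic forms whose exponent improves with $q$ appear in Sawin's work [S].

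**1.4.** *Notations.* Let $k=\mathbb F_q$ have odd characteristic $p$. We fix a smooth projective geometrically connected curve $X/k$, with function field $K$ and canonical bundle $\Omega$. We also fix an effective divisor $N\neq0$ and a nontrivial additive character $\psi$ of $k$.

Sheaves have coefficients in $\overline{\mathbb Q}_\ell\cong\mathbb C$. We write $\mathcal L_\psi$ and $\mathcal L_\omega$ for Artin–Schreier and Kummer sheaves, and $\operatorname{eu}$ for the Euler characteristic with compact supports. Cohomology and dimensions are taken over $\bar k$. The condition $\mathcal F\in{}^pD^{\le d}$ means that $\dim\operatorname{supp}\mathcal H^i\mathcal F\le d-i$ for all $i$.

The symbol $O(1)$ and the words "$M$ large" involve constants depending on $X$, $N$ and the object $\mathbf E$ of Section 3. They never depend on $L$ or $m$.

## CHAPTER 1. Algebraic part.

## 2. Extensions and quadratic forms

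**2.1.** Let $L$ be a line bundle on $X$ trivialized over $N$. Set
$$A=H^1(X,L^2(-N)),\qquad A^*=H^0(X,L^{-2}\otimes\Omega(N)).$$
Fix a nonzero $m\in A^*$, viewed as a linear form on $A$. Let $D=\sum e_y\,y$ be its divisor over $\bar k$, and put
$$M=\deg D,\qquad |m|=q^M,\qquad s(m)=\sum_y\lfloor e_y/2\rfloor .$$
We call $m$ *squarefree* if $s(m)=0$. By Riemann–Roch, both $-2\deg L$ and $\dim A$ are equal to $M+O(1)$.

**2.2.** Let $\mathcal B$ be the stack of triples $(E,\delta,\epsilon)$. Here $E$ is a bundle of rank two, $\delta:\det E\cong\mathcal O$, and $\epsilon:E|_N\cong\mathcal O_N^2$ has determinant $\delta|_N$. This stack is smooth, with tangent space $H^1(X,\operatorname{Sym}^2E(-N))$. The group $\mathbb G_m$ acts on it by
$$\lambda\cdot(E,\delta,\epsilon)=(E,\lambda\delta,\operatorname{diag}(\lambda,1)\epsilon).$$

**2.3.** The space $A$ classifies extensions $0\to L\to E\xrightarrow{\operatorname{pr}}L^{-1}\to0$ with a splitting over $N$. We need an explicit model of them.

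Choose an effective divisor $\Sigma$, disjoint from $N$, so large that $H^0(L^2(\Sigma)/L^2)\to A$ is onto. Let $x\mapsto\tilde x$ be a linear section of this map. Set
$$E_x=\{(u,w)\in L(\Sigma)\oplus L^{-1}\ :\ u\equiv\tilde xw \bmod L\}. \tag{1}$$
With its evident determinant and level structure, this bundle defines a morphism $h:A\to\mathcal B$. The map $(u,w)\mapsto(\lambda u,w)$ gives an isomorphism
$$\lambda\cdot h(x)\cong h(\lambda x). \tag{2}$$

**2.4.** By a *form* on $E_x$ we mean a quadratic form $\varphi\in H^0(\operatorname{Sym}^2E_x^*\otimes\Omega(N))$. Its restriction $\varphi|_L$ belongs to $A^*$. Consider the constructible sets
$$Z_m=\{x:\ \varphi|_L=m\text{ for some form }\varphi\text{ on }E_x\},$$
$$Z_0=\{x:\ \varphi|_L=0\text{ for some form }\varphi\ne0\text{ on }E_x\}.$$
Write $\bar x$ for the image of $x$ in $H^1(L^2)$. The fibers of $x\mapsto\bar x$ have dimension at most $\deg N$.

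**2.5. Lemma.** $\dim Z_m\le s(m)+O(1)$.

**Proof.** Suppose $\varphi|_L=m$. Take a local basis of $E_x$ of determinant one whose first vector spans $L$. In the corresponding coordinates
$$\varphi=m\xi_1^2+2\beta \xi_1\xi_2+\gamma \xi_2^2 .$$
The discriminant $\Delta=\beta^2-m\gamma$ is a global section of $\Omega(N)^{2}$.

Pairing with $L$ under the polarization of $\varphi$ gives a map $\theta:E_x\to L^{-1}\otimes\Omega(N)$ whose restriction to $L$ is $m$. Over $D$ this map factors through $\operatorname{pr}$. Hence $\beta|_D$ is a well defined element of $H^0(D,\Omega(N))$, and
$$\beta|_D^{\,2}=\Delta|_D. \tag{3}$$

The map $(\theta,\operatorname{pr})$ sends $E_x$ into the sheaf
$$\{(u,w)\in L^{-1}\otimes\Omega(N)\oplus L^{-1}:\ u|_D=\beta w|_D\}.$$
This sheaf is an extension of $L^{-1}$ by $L^{-1}\otimes\Omega(N-D)\cong L$. Our map is a morphism of extensions, hence an isomorphism. So $\bar x$ is the image of $\beta|_D$ under a fixed linear map.

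The section $\Delta$ ranges over a space of dimension $O(1)$. For fixed $\Delta$, equation (3) splits into independent equations $\beta^2=\Delta$ in the rings $\bar k[\varpi]/\varpi^{e}$, where $e=e_y$. There are two cases.

If $\Delta=0$ in this ring, the solutions form the ideal $(\varpi^{\lceil e/2\rceil})$, of dimension $\lfloor e/2\rfloor$.

Otherwise a solution exists only if $\Delta$ has even order $2j<e$. Then $\beta=\varpi^jv$, where the unit $v$ is taken modulo $\varpi^{e-j}$ and is determined up to sign modulo $\varpi^{e-2j}$. The solutions have dimension $j<e/2$.

Summing over $y$ proves the lemma. $\Box$

**2.6. Lemma.** *For $M$ large, $\dim Z_0\le O(1)$.*

**Proof.** A form with $\varphi|_L=0$ is the product of $\operatorname{pr}$ and a homomorphism $\kappa:E_x\to L\otimes\Omega(N)$. Put $\beta=\kappa|_L\in H^0(\Omega(N))$.

If $\beta=0$, then $\varphi$ is a section of $L^2\otimes\Omega(N)$, and so vanishes for $M$ large. If $\beta\neq0$, then $\kappa$ splits the pushout of $E_x$ along $\beta$. Thus $\bar x$ lies in the kernel of
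$$\beta:H^1(L^2)\to H^1(L^2\otimes\Omega(N)).$$
This kernel has dimension at most $\deg\Omega(N)$, and $\beta$ ranges over a fixed space. $\Box$

**2.7. Theorem.** *For $M$ large, the morphism $(h,m):A\to\mathcal B\times\mathbb A^1$ is smooth outside a nonempty closed cone $Z$ with $\dim Z\le s(m)+O(1)$.*

**Proof.** Let $Z$ be the locus where the morphism is not smooth. It is closed, and it is a cone by (2). Source and target are smooth, so $x\in Z$ exactly when the tangent map at $x$ is not onto.

The differential of $h$ is induced by the inclusion $L^2\subset\operatorname{Sym}^2E_x$. By Serre duality, the transpose of the differential of $(h,m)$ is $(\varphi,c)\mapsto\varphi|_L+cm$, up to a nonzero scalar on $\varphi$. Hence $Z=Z_m\cup Z_0$, and $0\in Z_m$. Now apply 2.5 and 2.6. $\Box$

## 3. Equations for an orbit

**3.1.** Fix $\mathbf E=(E,\delta,\epsilon)\in\mathcal B(k)$. Let $Y$ be the scheme of triples $(x,\lambda,\alpha)$, where $x\in A$, $\lambda\in\mathbb G_m$ and $\alpha:\lambda\cdot\mathbf E\cong h(x)$. Let $\pi:Y\to A$ be the projection.

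To give $\alpha$ is to give a homomorphism $E\to E_x$ such that
$$\alpha|_N=\operatorname{diag}(\lambda,1)\,\epsilon. \tag{4}$$
Indeed, the determinant of a homomorphism is constant on $X$, and (4) forces it to be $\lambda$. In particular $\alpha$ determines $\lambda$, so the fibers of $\pi$ have dimension at most $\dim\operatorname{End}E$.

**3.2. Lemma.** *Let $M$ be large.*

(i) *$Y$ is smooth and equidimensional.*

(ii) *$Y$ is a closed subscheme of an affine space of dimension $2M+O(1)$, defined by at most $M+O(1)$ equations of degree $\le2$. The map $\pi$ is linear in these coordinates.*

**Proof.** (i) Send a point of $Y$ to $(\lambda,w)$, where $w=\operatorname{pr}\circ\,\alpha$. Then $w:E\to L^{-1}$ is surjective, and $w|_N$ is the second row of $\epsilon$. Such maps $w$ form an open subset of an affine space.

Conversely, let such a pair $(\lambda,w)$ be given. The form $\lambda\delta$ identifies $\ker w$ with $L$, and the kernel of the first row of $\epsilon$ splits the resulting extension over $N$. This determines $x$. It also determines $\alpha$, because $H^0(L^2(-N))=0$. The two constructions work in families and are mutually inverse.

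(ii) By (1), a homomorphism $E\to E_x$ is a pair $u\in H^0(E^*\otimes L(\Sigma))$, $w\in H^0(E^*\otimes L^{-1})$ with $\operatorname{pol}(u)=\tilde xw$. Here $\operatorname{pol}$ is the polar part along $\Sigma$.

For $M$ large, $H^0(E^*\otimes L)=0$, so $\operatorname{pol}$ is injective. Its cokernel embeds in $H^1(E^*\otimes L)$, which has dimension $M+O(1)$. Thus $u$ exists if and only if $(x,w)$ satisfies at most $M+O(1)$ bilinear equations. When it exists, $u$ is a bilinear function of $(x,w)$.

Take as coordinates $x,w,\lambda,\lambda'$. There are $2M+O(1)$ of them. It remains to impose $\lambda\lambda'=1$ and (4), which are $O(1)$ equations of degree $\le 2$. $\Box$

## CHAPTER 2. Geometric part.

## 4. Vanishing cycles along a linear form

In this section $A$ is any finite dimensional vector space over $\bar k$, and $m$ is a nonzero linear form on it.

**4.1.** A complex $\mathcal F\in D^b_c(A)$ is *$\omega$-homogeneous* if its inverse image under the action $\mathbb G_m\times A\to A$ is isomorphic to $\mathcal L_\omega\boxtimes\mathcal F$. Here $\mathcal L_\omega$ is a Kummer sheaf of finite order. For such a complex set
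$$\Phi_m(\mathcal F)=R\Gamma_c(A,\mathcal F\otimes\mathcal L_\psi(m)).$$
This is our $\ell$-adic substitute for the functor of vanishing cycles at the origin in [FS, §7].

**4.2.** We call $m$ *transversal* to $\mathcal F$ at $x$ if there are a smooth morphism $W\to A$ whose image contains $x$, and a morphism of schemes of finite type $b:W\to B$, such that

(a) $(b,m):W\to B\times\mathbb A^1$ is smooth;

(b) $\mathcal F|_W\cong b^*\mathcal G\otimes\mathcal N$, with $\mathcal G\in D^b_c(B)$ and $\mathcal N$ lisse of rank one.

**4.2.1. Lemma.** *Let $j$ be the inclusion of $\{m\ne0\}$ in $A$, and let $\mathcal L_\eta$ be a nontrivial Kummer sheaf. Suppose that $m(x)=0$ and that $m$ is transversal to $\mathcal F$ at $x$. Then $Rj_*(j^*\mathcal F\otimes\mathcal L_\eta(m))$ has zero stalk at $x$.*

**Proof.** By smooth base change and the projection formula, it suffices to treat $\mathcal G\boxtimes\mathcal L_\eta$ on $B\times\mathbb G_m$. Let $j_0:\mathbb G_m\to\mathbb A^1$ be the inclusion. By the Künneth formula [D1], the direct image of this complex is $\mathcal G\boxtimes Rj_{0*}\mathcal L_\eta$. Finally $Rj_{0*}\mathcal L_\eta=j_{0!}\mathcal L_\eta$. $\Box$

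**4.3. Theorem.** *Let $\mathcal F\in{}^pD^{\le d}(A)$ be $\omega$-homogeneous. Suppose that $m$ is transversal to $\mathcal F$ outside a nonempty closed cone $Z$. Then*
$$H^i\Phi_m(\mathcal F)=0\qquad\text{for } i>d+\dim Z+2 .$$

**Proof.** (a) We first make the character nontrivial. Choose $\eta\ne1$ with $\omega':=\omega\eta\ne1$. Let $v$ be the coordinate on $\mathbb A^1$, and set
$$A'=A\oplus\mathbb A^1,\quad \mathcal F'=\mathcal F\boxtimes j_{0!}\mathcal L_\eta,\quad m'=m+v,\quad Z'=Z\times\mathbb A^1 .$$
Then $\mathcal F'$ is $\omega'$-homogeneous and lies in ${}^pD^{\le d+1}$. Replacing $b$ by $b\times\mathrm{id}$ in 4.2, we see that $m'$ is transversal to $\mathcal F'$ outside $Z'$.

The cohomology $H^*_c(\mathbb G_m,\mathcal L_\eta\otimes\mathcal L_\psi)$ is one-dimensional and lies in degree $1$. Therefore $\Phi_{m'}(\mathcal F')\cong\Phi_m(\mathcal F)[-1]$.

(b) Put $H=\{m'=0\}$ and $U=\{m'=1\}$. The action map $\mathbb G_m\times H\to H$ is isomorphic to the projection. So homogeneity gives
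$$R\Gamma_c(\mathbb G_m)\otimes R\Gamma_c(H,\mathcal F')\cong R\Gamma_c(\mathbb G_m,\mathcal L_{\omega'})\otimes R\Gamma_c(H,\mathcal F')=0 .$$
Thus $R\Gamma_c(H,\mathcal F')=0$.

On $A'-H\cong\mathbb G_m\times U$, the complex $\mathcal F'\otimes\mathcal L_\psi(m')$ is $(\mathcal L_{\omega'}\otimes\mathcal L_\psi)\boxtimes\mathcal F'|_U$. Together with (a), this gives
$$H^i\Phi_m(\mathcal F)\cong H^i_c(U,\mathcal F').$$

(c) Let $\jmath:U\to\mathbb P(A')$ be the affine open embedding, and let $\mathcal C$ be the cone of $\jmath_!(\mathcal F'|_U)\to R\jmath_*(\mathcal F'|_U)$. The inverse image of $\mathcal F'|_U$ on $A'-H$ is $\mathcal F'\otimes\mathcal L_{\omega'^{-1}}(m')$. Apply Lemma 4.2.1 and smooth base change along $A'-\{0\}\to\mathbb P(A')$. It follows that $\mathcal C$ is supported on $\mathbb P(Z')$, which has dimension $\dim Z$.

By Artin's theorem [BBD, 4.1.1], $\mathcal C\in{}^pD^{\le d+1}$, and $H^i(U,\mathcal F')=0$ for $i>d+1$. If $H^a(\mathbb P(A'),\mathcal H^b\mathcal C)\ne0$, then
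$$a\le2\dim\operatorname{supp}\mathcal H^b\mathcal C\le(d+1-b)+\dim Z .$$
So $H^i(\mathbb P(A'),\mathcal C)=0$ for $i>d+1+\dim Z$. The exact sequence
$$H^{i-1}(\mathbb P(A'),\mathcal C)\to H^i_c(U,\mathcal F')\to H^i(U,\mathcal F')$$
completes the proof. $\Box$

## 5. Betti numbers

**5.1.** Our Kummer sheaves will be attached to functions whose degree grows with $M$. We therefore need a bound which does not involve this degree. We use three known results.

(a) (Deligne, see [Il].) On a smooth variety, the Euler characteristic of a lisse sheaf is unchanged by tensoring with a rank one lisse sheaf of finite order prime to $p$.

(b) ([AS].) For a Laurent polynomial $P$ on $\mathbb G_m^j$, the number $|\operatorname{eu}(\mathbb G_m^j,\mathcal L_\psi(P))|$ is at most $j!$ times the volume of the convex hull of $0$ and the exponents of $P$. For a polynomial of degree $\le3$ it is thus at most $3^j$.

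(c) ([K1, 3.4.1].) Let $V\subset\mathbb A^\nu$ be closed and smooth of pure dimension $e\ge1$, and let $\mathcal M$ be lisse on $V$. A general hyperplane section $V'$ is smooth, and the map $H^i(V,\mathcal M)\to H^i(V',\mathcal M)$ is bijective for $i<e-1$ and injective for $i=e-1$.

**5.2. Lemma.** *Let $V\subset\mathbb A^\nu$ be smooth, equidimensional and defined by $r$ equations of degree $\le2$. Let $F$ be an affine linear function, and let $\mathcal K$ be a rank one lisse sheaf on $V$ of finite order prime to $p$. Then*
$$\sum_i\dim H^i_c(V,\mathcal K\otimes\mathcal L_\psi(F))\le2(\nu+1)\,4^{\nu+r}.$$

**Proof.** Let $P_1,\dots,P_r$ be the equations. By 5.1(a) and integration over new variables $y_i$,
$$\operatorname{eu}(V,\mathcal K\otimes\mathcal L_\psi(F))=\operatorname{eu}(V,\mathcal L_\psi(F))=\operatorname{eu}\Big(\mathbb A^{\nu+r},\mathcal L_\psi\big(F+\sum y_iP_i\big)\Big).$$
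Decompose $\mathbb A^{\nu+r}$ into coordinate tori. By 5.1(b), the last number has absolute value at most
$$\sum_j\binom{\nu+r}{j}3^j=4^{\nu+r}.$$
The same bound holds for all smooth linear sections of $V$.

Let $\mathcal M$ be the dual of $\mathcal K\otimes\mathcal L_\psi(F)$. Put $b^i(V)=\dim H^i(V,\mathcal M)$ and $b(V)=\sum_i b^i(V)$. By Poincaré duality, $b(V)$ is the sum to be estimated. By 5.1(c) and Artin's theorem,
$$b^e(V)+\big(b^{e-1}(V')-b^{e-1}(V)\big)=(-1)^e\sum_i(-1)^i\big(b^i(V)-b^i(V')\big).$$
The bracket on the left is nonnegative, and the right side is at most $2\cdot4^{\nu+r}$. Hence $b(V)\le b(V')+2\cdot4^{\nu+r}$.

In dimension zero, $b$ equals the Euler characteristic. Induction on $e$ finishes the proof. $\Box$

## 6. Standard sheaves

We return to the notations of Chapter 1 and fix a character $\chi$ of $k^\times$.

**6.1.** Let $\widetilde{\mathcal B}\to\mathcal B$ be the $\mathbb G_m$-torsor of generators of the line $\det R\Gamma(X,E)$. The group $\mathbb G_m^2$ acts on it. In a pair $(\lambda,z)$, the element $\lambda$ acts as in 2.2 and $z$ multiplies the generator.

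We have canonically
$$\det R\Gamma(E_x)=\det R\Gamma(L)\otimes\det R\Gamma(L^{-1}).$$
A generator of the right side therefore lifts $h$ to a morphism $\tilde h:A\to\widetilde{\mathcal B}$. The isomorphism (2) acts by $\lambda$ on $L$ and trivially on $L^{-1}$. So for some integer $c$
$$\tilde h(\lambda x)\cong(\lambda,\lambda^c)\cdot\tilde h(x). \tag{5}$$

**6.2.** Fix $\widetilde{\mathbf E}\in\widetilde{\mathcal B}(k)$ over $\mathbf E$, and let $\iota:\mathbb G_m^2\to\widetilde{\mathcal B}$ be its orbit map. For a character $\omega$ of $k^\times$ we define the *standard sheaves*
$$\mathcal G_\omega=R\iota_!(\mathcal L_\omega\boxtimes\mathcal L_\chi),\qquad\mathcal F_\omega=\tilde h^*\mathcal G_\omega .$$

For a point $(x,\lambda,\alpha)$ of $Y$ there is a unique $z$ such that $\alpha$ carries $(\lambda,z)\cdot\widetilde{\mathbf E}$ to $\tilde h(x)$. Thus $z$ is an invertible function on $Y$, and $Y$ is the fiber product of $\tilde h$ and $\iota$. By base change,
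$$\mathcal F_\omega=R\pi_!\mathcal K_\omega,\qquad\text{where }\ \mathcal K_\omega=\mathcal L_\omega(\lambda)\otimes\mathcal L_\chi(z).$$
Consequently
$$\Phi_m(\mathcal F_\omega)=R\Gamma_c\big(Y,\mathcal K_\omega\otimes\mathcal L_\psi(m\circ\pi)\big). \tag{6}$$

**6.3. Lemma.** *Let $M$ be large. The complex $\mathcal F_\omega$ is homogeneous and lies in ${}^pD^{\le M+O(1)}$. The form $m$ is transversal to it outside the cone $Z$ of Theorem 2.7.*

**Proof.** By base change, the inverse image of $\mathcal G_\omega$ under the action of $\mathbb G_m^2$ is $\mathcal L_\omega\boxtimes\mathcal L_\chi\boxtimes\mathcal G_\omega$. By (5), $\mathcal F_\omega$ is then $\omega\chi^c$-homogeneous.

By 3.1, $\mathcal H^i\mathcal F_\omega=0$ for $i>2\dim\operatorname{End}E$. Since $\dim A=M+O(1)$, the second claim follows.

Let $x\notin Z$. Choose a smooth chart $B\to\widetilde{\mathcal B}$ of finite type whose image contains $\tilde h(x)$. Set $W=(A-Z)\times_{\mathcal B}B$, with projection $b:W\to B$. Then $W\to A$ is smooth. The morphism $(b,m)$ is smooth too, being a base change of $(h,m)|_{A-Z}$.

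The two maps $W\to\widetilde{\mathcal B}$, through $A$ and through $B$, differ by an invertible function $z'$. Hence $\mathcal F_\omega|_W\cong b^*(\mathcal G_\omega|_B)\otimes\mathcal L_\chi(z')$. $\Box$

**6.4. Theorem.** *There is a constant $C$, depending only on $X$, $N$ and $\mathbf E$, such that for $M$ large*

(i) $H^i\Phi_m(\mathcal F_\omega)=0$ *for* $i>M+s(m)+C$;

(ii) $\sum_i\dim H^i\Phi_m(\mathcal F_\omega)\le C\,(M+1)\,64^M$.

**Proof.** Part (i) follows from 6.3, 4.3 and 2.7. For (ii), apply Lemma 5.2 to (6). By Lemma 3.2 we may take $\nu=2M+O(1)$ and $r\le M+O(1)$. $\Box$

**6.5. Corollary.** *Let $Y_1\subset Y$ be the fiber over $\lambda=1$. There is a constant $C'$, independent of $L$ and $m$, such that for $M$ large*
$$\Big|\sum_{y\in Y_1(k)}\chi(z(y))\,\psi(m(\pi y))\Big|\le C'(M+1)\,64^M\,q^{(M+s(m))/2}.$$

**Proof.** By the Grothendieck trace formula, the sum is the average over $\omega$ of the traces of Frobenius on the complexes (6). The sheaf in (6) is pure of weight $0$. By Deligne's theorem [D2, 3.3.1], the eigenvalues on $H^i_c$ have absolute value at most $q^{i/2}$. Now apply 6.4. $\Box$

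## CHAPTER 3. Metaplectic forms.

## 7. Arbitrary function fields

**7.1.** Let $n$ divide $q-1$, and let $\mathbf A$ be the ring of adeles of $K$. We recall the geometric description of Kubota's $n$-fold cover of $SL_2(\mathbf A)$; see [Ku], [BD], [Ly], [GL].

Relative determinants of lattices define a central extension of $SL_2(\mathbf A)$ by $k^\times$. Kubota's cover is its pushout along $z\mapsto z^{\pm(q-1)/n}$. It splits canonically over $SL_2(K)$, over the integral points and over the upper unipotent subgroup.

Weil's uniformization then identifies genuine automorphic functions of principal level $N$ with functions $f$ on the isomorphism classes in $\widetilde{\mathcal B}(k)$ such that
$$f(z\cdot P)=\chi(z)f(P),\qquad z\in k^\times . \tag{7}$$
Here $\chi$ has order $n$. Every automorphic form has some level $N\ne0$. A cusp form has finite support in $\widetilde{\mathcal B}(k)$, by Harder's theorem; see [MW, I.2.9], which includes covering groups.

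**7.2.** The *normalized Fourier coefficient* of $f$ at $(L,m)$ is
$$\rho_f(L,m)=|A(k)|^{-1/2}\sum_{x\in A(k)}f(\tilde h(x))\,\psi(m(x)).$$
Its absolute value does not depend on the generator chosen in 6.1. In adelic terms it equals
$$|A(k)|^{1/2}\int_{\mathbf A/K}f\left(\begin{pmatrix}1&x\\0&1\end{pmatrix}\tilde t\right)\psi(\operatorname{Res}\,mx)\,dx .$$
Here $\tilde t$ is a lift of the diagonal matrix corresponding to $L$ with its trivialization, $\operatorname{Res}$ is the sum of the traces of the local residues, and $\mathbf A/K$ has volume one.

By Parseval's identity, the mean of $|\rho_f(L,m)|^2$ over $m\in A^*(k)$ is at most $\sup|f|^2$.

**7.3. Theorem.** *Let $f$ be a finitely supported function satisfying (7), for instance a cusp form of level $N$ on the $n$-fold cover of $SL_2(\mathbf A)$. There is a constant $c_f$ such that for all $L$ and all $m\neq0$*
$$|\rho_f(L,m)|\le c_f\,(M+1)\,64^M\,q^{s(m)/2}.$$

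**Proof.** For bounded $M$, use the trivial estimate $|\rho_f|\le|A(k)|^{1/2}\sup|f|$.

Let $M$ be large. Let $\mathbf E$ run over the finitely many classes in $\mathcal B(k)$ which lie under the support of $f$, and choose lifts $\widetilde{\mathbf E}$. Each isomorphism $\alpha:\mathbf E\cong h(x)$ over $k$ is a point $y$ of the corresponding variety $Y_1$. By (7),
$$f(\tilde h(x))=\chi(z(y))f(\widetilde{\mathbf E}).$$
For a given $x$ with $h(x)\cong\mathbf E$ there are $|\operatorname{Aut}\mathbf E|$ such points. Hence
$$\sum_{x\in A(k)}f(\tilde h(x))\psi(m(x))=\sum_{\mathbf E}\frac{f(\widetilde{\mathbf E})}{|\operatorname{Aut}\mathbf E|}\sum_{y\in Y_1(k)}\chi(z(y))\psi(m(\pi y)).$$
Apply 6.5 to each inner sum, and recall that $|A(k)|=q^{M+O(1)}$. $\Box$

**7.3.1. Corollary.** *Let $\varepsilon>0$ and $q>2^{6/\varepsilon}$. Every cusp form $f$ on the $n$-fold cover of $SL_2(\mathbf A)$ satisfies*
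$$\rho_f(L,m)\ll_{f,\varepsilon}|m|^{\varepsilon}$$
*for all squarefree $m$.*

**Proof.** We have $s(m)=0$ and $64^M=|m|^{6/\log_2q}$. $\Box$

**7.3.2.** *Remark.* For squarefree $m$ and $\Delta$ nonvanishing on $D$, equation (3) has $2^M$ solutions, given by a choice of sign at each zero of $m$. This is the dimension of a tensor product of $M$ two-dimensional modules, as in [FS, §§9–10]. It suggests that $64$ may be replaced by $2$. We have not proved this.

## 8. The rational function field

**8.1.** Let $K=k(t)$, and let $\chi$ be any character of $k^\times$. For $r\in K$, let $e(r)$ be the value of $\psi$ on the coefficient of $t^{-1}$ in the expansion of $r$ at infinity. For monic $c$ put $R(c,a)=\prod_{c(\theta)=0}a(\theta)$, so that $\chi(R(c,a))$ is the power residue symbol. Define
$$S_\chi(m,m_0;c)=\sum_{a\bar a\equiv1\bmod c}\chi(R(c,a))\;e\Big(\frac{m\bar a+m_0a}{c}\Big).$$
For the sum over monic $c$ of degree $l$, Weil's bound gives about $q^{3l/2}$. The conjecture of Linnik and Selberg predicts about $q^l$.

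**8.2. Theorem.** *Fix $m_0\in k[t]$ and an integer $\nu\ge0$. There is a constant $C$ such that for all $l\ge1$ and all squarefree $m\in k[t]$ with $|\deg m-2l|\le\nu$,*
$$\Big|\sum_{c\text{ monic},\ \deg c=l}S_\chi(m,m_0;c)\Big|\le C\,l\;q^{\,l\,(1+12/\log_2q)} .$$

**Proof.** We may assume that $l$ is large. Put $\mu=\max(\nu,\deg m_0)+2$ and $N=\mu\cdot\infty$. Let $L=\mathcal O(-l\cdot\infty)$, trivialized over $N$ by $t^{-l}$. Then $m\,dt\in A^*$, with $M=2l+O(1)$ and $s(m\,dt)=O(1)$.

Sort the coprime pairs $(c,a)$, with $c$ monic of degree $l$ and $\deg a<l$, by the values of $t^{-l}c$ and $t^{-l}a$ modulo $t^{-\mu}$. There are at most $q^{2\mu}$ classes, and $e(m_0a/c)$ is constant on each of them.

To a class attach the bundle $E=\mathcal O^2$ with the level structure
$$\epsilon=\begin{pmatrix}0&-t^l/c\\ t^{-l}c&t^{-l}a\end{pmatrix}\bmod t^{-\mu}.$$
These objects $\mathbf E$ lie in a finite set independent of $l$. By the proof of 3.2(i), the points of $Y_1(k)$ are exactly the maps $w=(c,a)$ in the given class.

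The kernel of $w$ is spanned by $(-a,c)$. Write $cc'+a\bar a=1$. The vector $(c',\bar a)$ splits $w$ over $\mathbb A^1$, and $(1/c,0)$ is the splitting at infinity prescribed by $\epsilon$. Their difference is $(\bar a/c)(-a,c)$. So the additive character in 6.5 is $e(\pm m\bar a/c)$, with a fixed sign.

The function $z$ is the determinant, on cohomology, of the Koszul complex $L\to\mathcal O^2\to L^{-1}$. By Cayley's formula [GKZ, Ch. 3], it is a constant multiple of $R(c,a)^{\pm1}$.

The two signs do not matter, since we may replace $m$ by $-m$ and $\chi$ by $\chi^{-1}$. Corollary 6.5 therefore bounds the contribution of each class by a constant times $l\,64^{2l}q^l$. $\Box$
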